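\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\NO}{\mathsf{NO}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}

\title[GW invariants of fivefolds and the Nekrasov--Okounkov formula]
{Gromov--Witten invariants of fivefolds\\ and the Nekrasov--Okounkov formula}
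\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Calabi--Yau fivefolds with a circle action whose fixed components are
projective threefolds, joined by families of orbits. We prove that the all-genus
Gromov--Witten series equals the K-theoretic partition function of Nekrasov and
Okounkov, interaction terms included, whenever the fixed threefolds satisfy the
cohomological descendant correspondence. The result is unconditional if each of
them is rational, is birational to a Fano complete intersection, or has a smooth
minimal model. The membrane indices are then rational functions whose expansions
have coefficients in $\Z[\frac12]$.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Membrane indices and stable pairs}
Let $Z$ be a Calabi--Yau fivefold with a torus action preserving its volume form.
Building on \cite{BS24}, Schuler \cite[Conj.~A]{Sch26} conjectures that the
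all-genus equivariant Gromov--Witten series can be written as
\begin{equation}\label{eq:omega}
 \GW_\beta(Z)=\sum_{k\mid\beta}\frac1k\,\Omega_{\beta/k}(q^k),
\end{equation}
where the \textbf{membrane index} $\Omega_\beta$ is a rational function of the
exponentiated weights, with coefficients in $\Z[\frac12]$ and cyclotomic poles.
He proves this by a vertex formalism when the invariant curves are isolated, every
fixed point has two opposite weights, and the curves avoid these two directions.

Nekrasov and Okounkov \cite[Conj.~2.1]{NO16} proposed a formula for the same index
when a circle acts with three-dimensional fixed locus. It is a K-theoretic count of
sheaves on the fixed threefolds, coupled by a term accounting for the orbits between
them. One therefore expects their partition function $\NO(Z)$ to equal
$\GW^\bullet(Z)=\exp\GW(Z)$. For a single threefold this is the K-theoretic
Gromov--Witten/pairs correspondence conjectured in \cite[Conj.~7.19]{BS24} and
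\cite[Conj.~A]{HS26}.

\subsection{Results}
Our fivefolds are the resolved conic bundles $zw=s_1\cdots s_r$ over a Calabi--Yau
fourfold $Y$, where the $s_i$ cut out smooth projective threefolds $X_i\subset Y$
(see \S\ref{sec:geometry}). The circle acts along the conics with fixed locus
$\bigsqcup_iX_i$. The class contains every Calabi--Yau total space of two line
bundles over a projective threefold. Neither the fixed points nor the orbits are
isolated.

\begin{mainthm}\label{thm:A}
Suppose that each $X_i$ is birational to $\PP^3$, to a smooth Fano complete
intersection in projective space, or to a smooth projective threefold with nef
canonical class. Then, in all genera and all curve classes,
\[ \GW^\bullet(Z)=\NO(Z). \]
\end{mainthm}

This follows from a statement about arbitrary threefolds: the K-theoretic formula is
a consequence of the cohomological correspondence of Pandharipande and Pixton.

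\begin{mainthm}\label{thm:B}
The identity $\GW^\bullet(Z)=\NO(Z)$ holds whenever each $X_i$ satisfies the
descendant correspondence \cite[Conj.~2]{PP14}.
\end{mainthm}

\begin{maincor}\label{cor:C}
Under the assumptions of either theorem, every $\Omega_\beta$ is a rational function
of $q^{1/2}$ whose expansion at $q=0$ has coefficients in $\Z[\frac12]$. If moreover
the stable pairs descendant series of the $X_i$ have poles only at $0$ and at roots
of unity, then \cite[Conj.~A]{Sch26} holds for $Z$.
\end{maincor}

\subsection{From the topological vertex to projective threefolds}
We write both sides as descendant series of the $X_i$, with an insertion
$\exp\int_Y\mathsf D$. Here $\mathsf D$ is a universal expression in Chern classes and
descendants. As $Y$ is a fourfold, only terms of degree at most four in the Chern
classes matter.

Now let $Y=\C^4$ with weights $(a,-a,b,-b)$, and let the $X_i$ be coordinate
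hyperplanes. This is exactly the situation of Schuler's vertex formalism, and both
sides can be computed. Each class $[X_i]$ takes four different values, which is just
enough to determine the relevant terms by interpolation. One coefficient is left
over, and the usual Calabi--Yau vertex fixes it. No general quintuple Hodge integral
has to be evaluated.

\subsection{Outline of the paper}
Section~\ref{sec:formula} defines the two series and deduces Corollary~\ref{cor:C}.
Section~\ref{sec:examples} contains examples. Theorem~\ref{thm:B} is proven in
Section~\ref{sec:proof}. Appendix~\ref{sec:app} shows that the descendant
correspondence is a birational invariant and deduces Theorem~\ref{thm:A}.

\subsection{Context \& Prospects}

\subsubsection{Earlier work}
For Calabi--Yau threefolds with invariant volume form, the K-theoretic correspondence
reduces to the conjecture of \cite{MNOP06}, proven by Pardon \cite{Par23}. Holmes and
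Schuler \cite{HS26} prove it for strip geometries with special torus actions and test
it numerically elsewhere. Giacchetto, Pandharipande and Schuler \cite{GPS26} derive it
for local curves in degree one from conjectural formulas for Hodge integrals.

Our main inputs are the vertex formalism of \cite{Sch26} and the toric descendant
correspondence of \cite{PP14}. The idea of recovering non-equivariant formulas from
special torus weights is used for cohomological descendants in \cite{OOP20}. The
appendix follows the relative/absolute method of \cite{MP06,HLR08,PP17}.

\subsubsection{Limitations}
We do not prove either conjecture in full. First, for threefolds outside the classes
of Theorem~\ref{thm:A} the result is conditional. Second, we do not locate the poles
of $\Omega_\beta$; we reduce this to a question about threefold descendants, for which
see \cite{AJ26}. Third, only the circle acts. A torus acting nontrivially on the $X_i$
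would detect Chern classes of every degree, so the general five-leg vertex is not
determined here.

\section{The Nekrasov--Okounkov formula}\label{sec:formula}

\subsection{Geometric preliminaries}\label{sec:geometry}
Let $Y$ be a smooth quasi-projective fourfold with trivial canonical bundle and let
$\mathcal L$ be a line bundle on $Y$. Let $\iota_i\colon X_i\hookrightarrow Y$,
$1\le i\le r$, be smooth connected projective divisors with equations $s_i$. They may
meet in any way, or coincide. Put
\[
 \cA_i=\mathcal L(X_1+\dots+X_i),\qquad \cB_i=\cA_i^{-1}(X_i),\qquad
 Z_i=\{z_iw_i=s_i\}\subset\Tot_Y(\cA_i\oplus\cB_i).
\]
Gluing the $Z_i$ by $z_iw_{i+1}=1$ gives a smooth quasi-projective Calabi--Yau
fivefold $Z$. Let $\C^\times$ scale $z_i$ with weight $u$ and $w_i$ with weight $-u$,
and put $q=e^u$. The action preserves the volume form. The fixed locus is
$\bigsqcup_iX_i$, with normal bundles $\cA_i\oplus\cB_i$. Over each point of
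$X_i\cap X_j$, $i<j$, a chain of orbits leads from $X_i$ to $X_j$.

For $r=1$ and $Y=\Tot K_X$ we obtain $\Tot_X(\cA\oplus\cB)$, for any factorisation
$K_X=\cA\otimes\cB$.

We write $x_i=[X_i]$, $\ell=c_1(\mathcal L)$, $\ell_i=c_1(\cA_i)$ and $c_k=c_k(Y)$.
Thus $c(X_i)=c(Y)/(1+x_i)$. We also put $[x]=e^{x/2}-e^{-x/2}$, so that $\hat A$ is the
genus of $x/[x]$.

\subsection{Gromov--Witten invariants}
A fixed stable map has a class $\beta_i\in H_2(X_i,\Z)$ in each fixed component, which
we record by $Q^{\beta_i}$. A degree $e$ cover of an orbit from $X_i$ to $X_j$ is
recorded by $Q_{ij}^e$, where $Q_{ij}=Q_i\cdots Q_{j-1}$. We grade curves by these data.
They determine the numerical class in $Z$, and for $r=1$ the homology class. Let
$\GW(Z)$ be the series of residues $\int_{[\overline M_g(Z)]^\vir}1$, summed over all
genera and nonzero degrees. Its coefficients lie in $\C((u))$.

\subsection{Stable pairs}
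Let $P=\prod_iP_{n_i}(X_i,\beta_i)$ be the product of the moduli spaces of stable
pairs. Denote the universal sheaves by $\mathbb F_i$, the virtual tangent bundles by
$T_i$ and the projections to $P$ by $\pi$. Put $d_i=c_1(X_i)\cdot\beta_i$ and
\[
 \mathbb I_i=\iota_{i*}\big((\cO-\mathbb F_i)\otimes K_{X_i}^{1/2}\big),\qquad
 \mathsf V_{ij}=-R\pi_*(\mathbb I_j^\vee\otimes\mathbb I_i)\in K^0(P)[\tfrac12].
\]
The square root is defined by the binomial series. With our conventions for signs and
square roots, the partition function of \cite{NO16} is
\begin{equation}\label{eq:NO}
\begin{split}
 \NO(Z)=\sum_{\boldsymbol\beta,\boldsymbol n}\ &\prod_i Q^{\beta_i}
 (-1)^{n_i+\ell_i\cdot\beta_i}q^{\,n_i-d_i/2}\\
 &\times\int_{[P]^\vir}\prod_i\hat A(T_i)\,
 e^{\frac12c_1(R\pi_*(\mathbb F_i\otimes(\cA_i-\cB_i)))}
 \prod_{i<j}\sum_{m\ge0}Q_{ij}^m\ch\Sym^m\mathsf V_{ij}.
\end{split}
\end{equation}
The identity $\GW^\bullet(Z)=\NO(Z)$ means that each coefficient of \eqref{eq:NO} is a
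rational function of $q^{1/2}$, and that the two sides agree after substituting $q=e^u$.

\subsection{The descendant correspondence}\label{sec:PP}
Let $X$ be a threefold with a class $\ell\in H^2(X,\Z)$, and put $d=c_1(X)\cdot\beta$.
For a polynomial $D$ in descendants $\tau_k(\gamma)$ let
\begin{align*}
 \langle D\rangle^{\PT}&=\sum_{\beta,n}Q^\beta(-1)^{n+\ell\cdot\beta}q^{\,n-d/2}
 \int_{[P_n(X,\beta)]^\vir}D,\\
 \langle D\rangle^{\GW}&=\sum_{\beta,g}Q^\beta(-1)^{\ell\cdot\beta}(-u)^d(-u^2)^{g-1}
 \langle D\rangle'_{g,\beta}.
\end{align*}
In the first line $\tau_k(\gamma)=\pi_*(\gamma\ch_{k+2}\mathbb F)$. In the second,
domains may be disconnected but have no contracted connected component. We use the same
brackets for the product theory of $X_1,\dots,X_r$.

Pandharipande and Pixton construct universal series
$\widetilde K_{\alpha,\hat\alpha}\in\C[c_1(X),c_2(X),c_3(X)]((u))$, indexed by partitions
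with $0<|\hat\alpha|\le|\alpha|$, and set
\begin{equation}\label{eq:rule}
 \overline{\textstyle\prod_j\tau_{\alpha_j-1}(\gamma_j)}
 =\sum_{\Pi}\pm\prod_{J\in\Pi}\sum_{\hat\alpha}
 \tau_{\hat\alpha}\Big(\widetilde K_{\alpha_J,\hat\alpha}\prod_{j\in J}\gamma_j\Big).
\end{equation}
Here $\Pi$ runs over set partitions, $\pm$ is the Koszul sign, and
$\tau_{\hat\alpha}(\gamma)$ is the insertion $\prod_j\tau_{\hat\alpha_j-1}$ of the
push-forward of $\gamma$ along the small diagonal. We say that $X$ \textbf{satisfies the
descendant correspondence} if, for all $D$, the coefficients of $\langle D\rangle^{\PT}$
are rational in $q^{1/2}$ and $\langle D\rangle^{\PT}=\langle\overline D\rangle^{\GW}$.
The variables $q$ and $iu$ of \cite{PP14} are our $-q$ and $u$.

\begin{thm}[{\cite[Thms.~1--3 and 7]{PP14}}]\label{thm:PP}
The rule \eqref{eq:rule} preserves the cohomological degree. It sends a monomial to a
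nonzero multiple of itself plus terms of smaller size $|\hat\alpha|$. Every smooth
quasi-projective toric threefold satisfies the descendant correspondence equivariantly.
\end{thm}

\subsection{On membrane indices}
\begin{proof}[Proof of Corollary~\ref{cor:C}]
The series $\sum_\beta Q^\beta\Omega_\beta$ is the plethystic logarithm of
$\GW^\bullet(Z)=\NO(Z)$, so each $\Omega_\beta$ is rational.

Binomial coefficients preserve $\Z[\frac12]$. Hence square roots of line bundles and
symmetric powers are defined in $K^0(P)[\frac12]$. By virtual Riemann--Roch \cite{FG10},
each integral in \eqref{eq:NO} is the virtual Euler characteristic of such a class, so
it lies in $\Z[\frac12]$. For the same reason the plethystic exponential preserves
coefficients in $\Z[\frac12]((q^{1/2}))$, and by induction on the degree so does its
inverse.

Each coefficient of $\NO(Z)$ is a finite $\mathbb Q$-linear combination of products of
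descendant series. Under the last assumption, multiplying $\Omega_\beta$ by suitable
factors $1-q^{n/2}$ therefore gives a Laurent polynomial. Its coefficients lie in
$\Z[\frac12]$ by the above.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Orbit classes}
If all $\beta_i$ vanish, no hypothesis on the $X_i$ is needed. The formula gives
$\prod_{i<j}(1-Q_{ij})^{-A_{ij}}$, where
\[ A_{ij}=\int_Y\hat A(Y)\,[x_i]\,[x_j]. \]
For a transverse intersection, $A_{ij}$ is the $\hat A$-genus of the surface
$X_i\cap X_j$ that parametrises the orbits. It is the membrane index in degree $Q_{ij}$,
and all other orbit classes have index zero.

\subsection{Nef divisors in a Calabi--Yau fourfold}
If the $X_i$ are nef in $Y$, then their canonical classes are nef and
Theorem~\ref{thm:A} applies. Only classes with $d_i=0$ contribute, so only the rank
$A_{ij}-X_j\cdot\beta_i-X_i\cdot\beta_j$ of $\mathsf V_{ij}$ matters. Writing
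$P_{n,\beta}$ for the numerical stable pair invariants and $Q_{ji}=Q_{ij}$, we get
\[
 \GW^\bullet(Z)=\prod_{i<j}(1-Q_{ij})^{-A_{ij}}\prod_i\sum_{\beta,n}
 (-1)^{n+\ell_i\cdot\beta}P_{n,\beta}(X_i)\,q^nQ^\beta
 \prod_{j\ne i}(1-Q_{ij})^{X_j\cdot\beta}.
\]

\subsection{The local cubic threefold}
Let $Z=\Tot_X\cO(-1)^{\oplus2}$ for a smooth cubic threefold $X$. The lines on $X$ form
a surface $F$ with $c_1^2=45$ and $c_2=27$. Since $\cO(-1)$ has no cohomology on a line,
the evaluation for smooth curves in \cite{NO16} reduces the sum over $n$ to its first
term. The all-genus series in degree one is therefore the constant
$\int_F\hat A(F)=\frac38$.

\section{Proof of the formula}\label{sec:proof}

\subsection{Local terms}
Choose dual bases $\gamma_\alpha,\gamma^\alpha$ of $H^*(X_i)$. Let $t_{i,k}^\alpha$ be
the supervariable coupled to $\tau_k(\gamma_\alpha)$ in the descendant potential, and put
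\[
 t_{i,k}=\sum_\alpha t^\alpha_{i,k}\gamma_\alpha,\qquad
 y_{i,k}=\sum_\alpha\gamma^\alpha\frac{\partial}{\partial t^\alpha_{i,k}},\qquad
 \deg t_{i,k}=1-k,\quad \deg y_{i,k}=k+2.
\]
On the stable pairs side $y_{i,k}$ inserts $\ch_{k+2}\mathbb F_i$. A \textbf{local term}
is a normally ordered operator
\begin{equation}\label{eq:local}
 \int_Yg\prod_{i\in S}\iota_{i*}(m_i).
\end{equation}
Here $S\neq\varnothing$, $g$ is a monomial in $c_2,c_3,c_4,\ell,x_1,\dots,x_r$, and $m_i$
is a possibly trivial monomial in the $t_{i,k}$ and $y_{i,k}$. The formal monomial
$g\prod_{i\in S}x_im_i$ is the \textbf{symbol} of the term. We write $\int$ for the
passage from symbols to terms. The degree of a term is the degree of its symbol minus four.

\begin{lem}\label{lem:wick}
A product of normally ordered exponentials of sums of local terms is again such an
exponential. Its exponent is a sum over connected graphs, given by a formula that does
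not depend on $(Y,\mathcal L,X_i)$. Along a graph the degrees add and the sets $S$ are
united.
\end{lem}

\begin{proof}
Apply Wick's theorem. Contracting $y_{i,k}$ with $t_{i,k}$ inserts the diagonal of $X_i$.
A contraction between two different terms merges their integrals into one integral over
$X_i$. This has the form \eqref{eq:local}, by the projection formula and the relation
$\iota_{j*}m\cdot\iota_{j*}m'=\iota_{j*}(x_jmm')$. A contraction inside one term inserts
$c_3(X_i)$. Both operations preserve the total degree.
\end{proof}

In our applications, finitely many graphs contribute to each coefficient.

\begin{defn}
A \textbf{density} $\mathsf D$ is a formal sum of symbols not involving $t$, with
coefficients in $\C((u))[[Q_1,\dots,Q_{r-1}]]$, such that:
\begin{enumerate}
\item[(D1)] The part free of the $Q_k$ is
$\sum_ix_i\,\mathsf D^\circ(c_2,c_3,x_i,\ell_i,y_i)$. The series
$\mathsf D^\circ(c_2,c_3,x,\ell,y)$ has only terms of degree at least four, and it
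vanishes for $x=\ell=0$.
\item[(D2)] Every other symbol is divisible by some $x_ix_j$ with $i\ne j$.
\end{enumerate}
\end{defn}

Define the \textbf{weight} of a term as its degree plus three times its degree in the
$Q_k$. All terms of $\int\mathsf D$ have positive weight, so $e^{\int\mathsf D}$ is defined.

\subsection{The two densities}

\begin{prop}\label{prop:G}
There is a density $\mathsf G$, depending only on $r$, such that
$\GW^\bullet(Z)=\langle e^{\int\mathsf G}\rangle^{\GW}$.
\end{prop}

\begin{proof}
\emph{Orbits.} We use virtual localisation \cite{GP99}. A component of a fixed stable map
either maps to some $X_i$ or covers an orbit closure. Call a node balanced if it joins two
covers of the same degree, one arriving at some $X_k$ and one leaving it. No other node on
a cover can be smoothed within the fixed locus. The fixed loci are thus indexed by graphs.
The edges are maximal chains of covers with balanced nodes. The vertices are stable maps to
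the $X_i$, or unstable points of valence one or two.

Consider an edge of degree $e$ from $X_i$ to $X_j$. Let $W\to\C^r$ be the flat toric family
defined by the equations of \S\ref{sec:geometry}, with the $s_k$ as coordinates. Then
$Z\to Y$ is the pull-back of $W$ along the map
\[ Y\longrightarrow[\C^r/(\C^\times)^{r+1}] \]
given by $(s_1,\dots,s_r,\mathcal L)$. Edges have genus zero. Hence their moduli space, its
virtual class and its virtual normal bundle are pulled back from those for $W$. The edge
space for $W$ is proper over the linear subspace $\{s_i=s_j=0\}$, whose equivariant Chow
group is free of rank one over $\mathbb Q[\ell,x_1,\dots,x_r]$. So the edge contributes a
universal series in $\ell,x_1,\dots,x_r$ over $\mathbb Q[u^{\pm1}]$, times the refined
intersection of $X_i$ and $X_j$.

The tangent weights $\omega$ at the ends of the edge are $(u+\ell_i)/e$ and
$(x_j-u-\ell_j)/e$. Apart from powers of the Euler class of $\cA\oplus\cB$, a flag at a
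stable vertex contributes $1/(\omega-\psi)$, and an unstable vertex contributes $\omega$ or
$1/(\omega+\omega')$. All denominators involve $u$, because balanced nodes are not vertices.
We can therefore expand them in the other classes. A stable vertex of class zero has moduli
space $\overline M_{g,n}\times X_i$ and contributes a universal series in Chern classes.

Now sum over the connected subgraphs made of edges and vertices of class zero, using the
relations in the proof of Lemma~\ref{lem:wick}. This gives a sum $\mathsf O$ of local terms
with $|S|\ge2$, each divisible by some $Q_{ij}$, such that
\[ \GW^\bullet(Z)=e^{\mathsf O}\prod_i\cZ^{\mathrm{tw}}_i\Big|_{t=0}. \]
Here $\cZ^{\mathrm{tw}}_i$ is the descendant potential of $X_i$ without contracted connected
components, twisted by $1/e(R\pi_*f^*(\cA_i\oplus\cB_i))$.

\emph{Removing the twist.} By Riemann--Roch, the twisting class equals
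\[
 (-1)^{\ell_i\cdot\beta}(-u)^d(-u^2)^{g-1}
 \exp\sum_{k\ge1}\frac{(k-1)!}{u^k}\ch_k\big((-1)^kR\pi_*f^*\cA_i+R\pi_*f^*\cB_i\big).
\]
The prefactor is the one in $\langle-\rangle^{\GW}$. By Grothendieck--Riemann--Roch on the
universal curve, inserting $\ch_k$ acts on the full twisted descendant potential by a
differential operator of order at most two \cite{CG07}. This operator is a sum of local
terms of degree at least $k$. The logarithm of the class zero potential is also a sum of
local terms, of degree zero. Conjugating by that potential and using Lemma~\ref{lem:wick},
we find
\[ \cZ_i^{\mathrm{tw}}={:}\,e^{\mathsf U_i}{:}\ \cZ_i, \]
where $\cZ_i$ is the untwisted potential and $\mathsf U_i$ is a universal sum of local terms
of positive degree.

Suppose that the Chern roots of $\cA_i$ and $\cB_i$ are set to zero. Then the operators with
$k$ odd cancel. Those with $k$ even vanish, as in Mumford's formula, because $B_{k+1}=0$.
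So the integrand of $\mathsf U_i$ on $X_i$ vanishes for $x_i=\ell_i=0$. Applying
Lemma~\ref{lem:wick} once more and setting $t=0$ gives $\mathsf G$.
\end{proof}

\begin{prop}\label{prop:N}
There is a density $\mathsf N$, depending only on $r$, such that
$\NO(Z)=\langle e^{\int\mathsf N}\rangle^{\GW}$ whenever the $X_i$ satisfy the descendant
correspondence.
\end{prop}

\begin{proof}
Put $I_i=1-\sum_ky_{i,k}$ and $I_i^\vee=1-\sum_k(-1)^ky_{i,k}$. Grothendieck--Riemann--Roch
gives
\begin{equation}\label{eq:GRR}
 \ch T_i=\int_{X_i}(1-I_i^\vee I_i)\operatorname{td}(X_i),\qquad
 \ch\mathsf V_{ij}=\int\hat A(Y)\,[x_i]\,[x_j]\,I_iI_j^\vee.
\end{equation}
The class $\log\hat A(T_i)$ is a linear combination of the $\ch_{2k}T_i$ with $k\ge1$.
Moreover
\[
 \sum_mQ^m\Sym^m\mathsf V=\exp\sum_{k\ge1}\frac{Q^k}{k}\Psi^k\mathsf V,
\]
where the Adams operation $\Psi^k$ multiplies $\ch_j$ by $k^j$. Hence the integrand in
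\eqref{eq:NO} is $e^{\int\mathsf N'}$ for a universal $\mathsf N'$. It is a density. Indeed,
for $x_i=\ell_i=0$ the determinant term vanishes, and $(1-I_i^\vee I_i)\operatorname{td}(X_i)$
has no component of odd degree.

The rule \eqref{eq:rule} obtains the stable pairs potential from the Gromov--Witten potential
by applying the exponential of a sum of local terms of degree zero. Lemma~\ref{lem:wick}
therefore turns $\mathsf N'$ into a density $\mathsf N$ with
$\langle e^{\int\mathsf N'}\rangle^{\PT}=\langle e^{\int\mathsf N}\rangle^{\GW}$.
\end{proof}

Put $\delta=\mathsf G-\mathsf N$. It remains to show that $\int\delta=0$ for projective $X_i$.

\subsection{Test geometries}\label{sec:tests}
Let $S$ be a toric surface whose compact invariant curves form a chain $C,C_1,\dots,C_N$,
with $C_j^2=-2$. Let $X=S\times\C$. Denote by $p$ the free end of $C$, and put $p'=C\cap C_1$.
We let a two-dimensional torus act with weights $(w,v,-v-w)$ at $p'$, where $w$ is tangent to
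$C$ and $v$ is the weight of $\C$. There are two types:
\[
 \text{I: } C^2=-2,\ T_pX=(-w,v,w-v);\qquad
 \text{II: } C^2=-1,\ T_pX=(-w,v,-v).
\]
At every fixed point other than $p$ the weights sum to zero.

\smallskip\noindent\textbf{Test I.}
Let $r=1$ and let $X_1$ be of type I. Fix $n\in\Z$. Let $\cA_1=\cB_1^{-1}$ have weight $nw$ at
$p$ and weight zero at the other fixed points.

\smallskip\noindent\textbf{Test II.}
Let $Y=\C^4$ have weights $(a,-a,b,-b)$, and let $\ell$ be an independent parameter. Choose any
$r$ coordinate hyperplanes, so that $x_i\in\{\pm a,\pm b\}$. Define $v_i$ by $x_iv_i=ab$.
Identify the $i$-th hyperplane with the chart at $p$ of a threefold $X_i$ of type II, with
$(w,v)=(x_i,v_i)$. Extend $\cA_i$ to $X_i$ as the trivial bundle of weight $\ell_i$, and put
$\cB_i=K_{X_i}\otimes\cA_i^{-1}$. Glue $\Tot_{X_i}(\cA_i\oplus\cB_i)$ to the conic bundle over
$\C^4$ along the chart $Z_i$.

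\smallskip
The result is a formal toric fivefold. As in \cite{LLLZ09}, its Gromov--Witten series is
defined by the localisation sum. The proofs of Propositions~\ref{prop:G} and~\ref{prop:N}
apply equivariantly to both tests, by Theorem~\ref{thm:PP}. All series are expanded by degree
in the weights other than $u$. The terms in (D1) are integrated over the $X_i$. The terms in
(D2) come from orbits, which lie over $\C^4$, so they receive a contribution only from $p$.

\subsubsection{The vertex formula}
We recall \cite[Thm.~C]{Sch26}. Its proof rearranges the localisation sum, so it applies to
formal toric fivefolds. Suppose that each vertex has weights $\pm\epsilon$ in two noncompact
directions. Suppose that the other three half-edges have weights $\epsilon_h$ summing to zero,
and order them cyclically by $\sigma=(h_1h_2h_3)$. Then $\GW^\bullet$ is a sum over partitions
$\mu_h$ on the compact half-edges. A vertex with partitions $\mu_1,\mu_2,\mu_3$ contributes
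\[
 e^{\epsilon\kappa(\mu_1)/2}s_{\mu_3}(e^{\epsilon\rho})\sum_\nu
 s_{\mu_1^t/\nu}(e^{\epsilon(\rho+\mu_3)})\,s_{\mu_2/\nu}(e^{\epsilon(\rho+\mu_3^t)}).
\]
Here $\rho=(-\frac12,-\frac32,\dots)$, and $\kappa(\mu)$ is twice the sum of the contents
$c(\square)$.

Along an edge $(h,h')$, the pairs $(\epsilon,\epsilon_{\sigma h})$ and
$(\epsilon',\epsilon_{\sigma h'})$ agree up to order, signs and multiples of $\epsilon_h$. Let
$\mathsf p$ be the number of signs and $\mathsf f$ the sum of the multiples. Then
$\mu_{h'}=\mu_h$ for $\mathsf p$ even and $\mu_{h'}=\mu_h^t$ for $\mathsf p$ odd. The edge
contributes
\[
 (-1)^{(\mathsf f+\mathsf p)|\mu_h|}\exp\Big(\frac{\kappa(\mu_h)}2\,
 \frac{\epsilon\,\epsilon_{\sigma h}-(-1)^{\mathsf p}\epsilon'\epsilon_{\sigma h'}}{\epsilon_h}\Big).
\]

At $p'$ and beyond, we take $\epsilon$ to be the full weight of $\cA$. We let $\sigma$ send the
half-edge pointing towards $p$ to the direction $v$. Let $\eta$ be the partition on $C$ at $p'$,
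and let $R_j$ record the degree on $C_j$. As in \cite{IKP06}, the skew Cauchy identity sums this
part of the diagram to
\[
 \Xi_\eta(e^\epsilon)=\Xi_\varnothing(e^\epsilon)\,
 s_\eta(e^{\epsilon\rho},R_1e^{\epsilon\rho},R_1R_2e^{\epsilon\rho},\dots).
\]
For $N\ge m$, the $\Xi_\eta$ with $|\eta|=m$ are linearly independent series in the $R_j$.

\subsubsection{Stable pairs on the test threefolds}
Let $C_\eta$ be the thickening of $C$ with cross-section $\eta$, whose columns run in the
direction $v$. We index the boxes of $\eta$ by row $i\ge0$ and column $j\ge0$, so that
$c(\square)=j-i$. Write $h(\square)$ for the hook lengths. Then
\[
 s_\eta(q^\rho)=\frac{q^{\kappa(\eta)/4}}{\prod_\square[h(\square)u]}
 =\frac{m_\eta}{\prod_\square(1-q^{h(\square)})},\qquad
 m_\eta=(-1)^{|\eta|}q^{\sum_\square(j+1/2)}.
\]
We use two standard facts about localisation for stable pairs.

\begin{enumerate}
\item[(a)] On a Calabi--Yau diagram with at most two legs at each vertex, the stable pairs
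weight of a labelling by partitions is its topological vertex weight
\cite{MNOP06,ORV06,PT09}. Thus the sum over all configurations at $p'$ and beyond is
$\Xi_\eta(q)/m_\eta$. In type I the total weight of $\eta$ is $s_\eta(q^\rho)\Xi_\eta(q)$,
and the factor $\prod_\square(1-q^{h(\square)})^{-1}$ counts the boxes added at $p$.
\item[(b)] If the two weights normal to a single leg are opposite, the fixed loci with boxes
added at that vertex have zero virtual class. The reason is the invariant symplectic form on
the normal plane \cite{OP10,MPT10}. This applies at $p$ in type II.
\end{enumerate}

In type II the edge term is computed as follows. A box with arm length $\alpha$ and hook length
$h$ gives two line bundles on $C$ in the tangent bundle of the Hilbert scheme. They have degrees
$\alpha$ and $-\alpha-1$, and they contribute
\[
 \frac{\prod_{k=1}^{\alpha}(-hv-kw)}{\prod_{k=0}^{\alpha}(hv+kw)}=\frac{(-1)^\alpha}{hv}.
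\]
We also have $\chi(\cO_{C_\eta})=\sum_\square(\alpha+1)=\sum_\square(j+1)$ and $d=|\eta|$. So in
type II the total weight of $\eta$ in $\langle-\rangle^{\PT}$ is
\begin{equation}\label{eq:weightII}
 \Xi_\eta(q)\Big/\prod_\square h(\square)v.
\end{equation}

\begin{prop}\label{prop:tests}
In Tests I and II we have $\GW^\bullet=\NO$.
\end{prop}

\begin{proof}
We suppress the variables recording the degrees on the curves $C$.

\emph{Test I.} At $p$ take $\epsilon=u+nw$ and let $\sigma$ send $C$ to the direction $v$. For the
edge $C$ we have $\mathsf p=0$ and $\mathsf f\equiv n$. The Gromov--Witten weight of $\eta$ is
therefore
\begin{equation}\label{eq:testI}
 (-1)^{n|\eta|}e^{-nv\kappa(\eta)/2}\,s_\eta(e^{(u+nw)\rho})\,\Xi_\eta(q).
\end{equation}
On the stable pairs side, the sign is $(-1)^{\ell_1\cdot\beta}$ and $\hat A(T_1)=1$. The determinant
factor is $e^{nw\chi_p}$, where $\chi_p$ is the degree zero part of the local character of
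$\mathbb F$ at $p$. If $k$ boxes are added at $p$, expanding
$\sum_\square e^{-iv-j(w-v)}/(1-e^w)$ gives
\[
 \chi_p=k+\sum_\square\Big(j+\frac12\Big)-\frac{v\,\kappa(\eta)}{2w}.
\]
This factor replaces $q$ by $qe^{nw}$ in $s_\eta(q^\rho)$ and multiplies by $e^{-nv\kappa(\eta)/2}$.
By (a) we obtain \eqref{eq:testI}.

\emph{Test II, maps.} Put $u_i=u+\ell_i$. At the fixed point $p\in X_i$ the half-edges $\cB_i$,
$\cA_i$, $C$ have weights $x_i-u_i$, $u_i$, $-x_i$. Order them in this way and take $\epsilon=v_i$.

For the edge $C$, both $\mathsf p$ and $\mathsf f$ are odd. Its partition at $p$ is $\eta_i^t$ and
its weight is $e^{v_i\kappa(\eta_i)/2}$. This turns $s_{\eta_i^t}(e^{v_i\rho})$ into
$s_{\eta_i}(e^{v_i\rho})$.

For the edge from $\cA_i$ to $\cB_{i+1}$, we have $\epsilon_{\sigma h}=-x_i$ and
$\epsilon_{\sigma h'}=x_{i+1}+u_i$. Since $x_iv_i=x_{i+1}v_{i+1}$, again $\mathsf p$ and $\mathsf f$
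are odd. Its partitions are $\mu_i$ and $\mu_i^t$, and its weight is $e^{v_{i+1}\kappa(\mu_i)/2}$.
This cancels the prefactor of the next vertex. The $i$-th vertex is left with
\[
 s_{\eta_i}(e^{v_i\rho})\sum_\nu s_{\mu_{i-1}/\nu}(e^{v_i(\rho+\eta_i^t)})\,
 s_{\mu_i/\nu}(e^{v_i(\rho+\eta_i)}),\qquad \mu_0=\mu_r=\varnothing.
\]
Summing over the $\mu_i$ by the skew Cauchy identity, the weight of $(\eta_1,\dots,\eta_r)$ is
\begin{equation}\label{eq:testII}
 \prod_is_{\eta_i}(e^{v_i\rho})\,\Xi_{\eta_i}(e^{u_i})\prod_{i<j}\exp\sum_{k\ge1}
 \frac{Q_{ij}^k}k\,p_k(e^{v_i(\rho+\eta_i)})\,p_k(e^{v_j(\rho+\eta_j^t)}),
\end{equation}
where the $p_k$ are the power sums.

\emph{Test II, pairs.} The constant weight $\ell_i$ replaces $q$ by $e^{u_i}$. Apart from this, only
$p$ contributes to the integrand, and by (b) no boxes are added there. The local character of $T_i$
at $p$ is $\sum_\square(e^{hv_i}+e^{-hv_i})/(1-e^{x_i})$. Its even part is half the numerator, so
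\[ \hat A(T_i)=\prod_\square\frac{h(\square)v_i}{[h(\square)v_i]}. \]
The character of $R\pi_*(\mathbb F_i\otimes(\cO-K_{X_i}))$ is $\sum_\square e^{v_ic(\square)}$. So the
determinant factor is $e^{v_i\kappa(\eta_i)/4}$. Multiplying these two factors by \eqref{eq:weightII}
gives the first product in \eqref{eq:testII}.

At $p$ we also have
\[
 I_i=1+[v_i]^2\sum_\square e^{v_ic(\square)}=[v_i]\,p_1(e^{v_i(\rho+\eta_i)}),\qquad
 I_j^\vee=[v_j]\,p_1(e^{v_j(\rho+\eta_j^t)}).
\]
Now $[x_i][v_i]=[a][b]$, and $\hat A(Y)$ integrates to $1/([a][b])^2$. Hence \eqref{eq:GRR} gives
\[ \ch\mathsf V_{ij}=p_1(e^{v_i(\rho+\eta_i)})\,p_1(e^{v_j(\rho+\eta_j^t)}). \]
This yields the second product in \eqref{eq:testII}.
\end{proof}

\subsection{Vanishing of the discrepancy}

\begin{lem}\label{lem:faithful}
Fix one of the two types. Let $D$ be a polynomial in the $\tau_k(p)$, with coefficients in
$\C(v,w,\ell)((u))$. If $\langle D\rangle^{\GW}=0$ for all $N$, then $D=0$.
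\end{lem}

\begin{proof}
By Theorem~\ref{thm:PP}, $D=\overline E$ for a polynomial $E$ of the same kind, and
$\langle E\rangle^{\PT}=0$. Let $\langle E\rangle_\eta$ be the sum over box configurations at $p$ with
leg $\eta$ and insertion $E$. The edge weights are nonzero and the $\Xi_\eta$ are linearly independent.
So $\langle m\rangle_\eta$ is rational in $q$ for each monomial $m$, and $\langle E\rangle_\eta=0$ for all
$\eta$.

Suppose $E\ne0$. The equations $\langle E\rangle_\eta=0$ are linear with coefficients rational in $q$.
They therefore have a solution that is polynomial in $q$ and nonzero at $q=0$. Setting $q=0$ removes all
added boxes. We get a nontrivial polynomial relation among the $\ch_{k+2}(\cO_{C_\eta})|_p$, valid for
every $\eta$.

These functions generate the same algebra as the sums $\sum_\square(iv+jv')^k$, $k\ge0$, where $v,v'$ are
the normal weights. As polynomials in the row lengths, these sums have leading terms
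$v'^k\sum_i\eta_i^{k+1}/(k+1)$. So they are algebraically independent, a contradiction.
\end{proof}

\begin{prop}\label{prop:vanish}
\begin{enumerate}
\item[(i)] The series $\delta^\circ$ vanishes for $x=0$.
\item[(ii)] The density $\delta$ vanishes for $(c_2,c_3,c_4)=(-a^2-b^2,0,a^2b^2)$ and any choice of
$x_1,\dots,x_r\in\{\pm a,\pm b\}$.
\end{enumerate}
\end{prop}

\begin{proof}
In both tests, Propositions~\ref{prop:G}, \ref{prop:N} and \ref{prop:tests} give
\begin{equation}\label{eq:equal}
 \langle e^{\int\mathsf G}\rangle^{\GW}=\langle e^{\int\mathsf N}\rangle^{\GW}.
\end{equation}

In Test I we have $x=\ell=0$ away from $p$. By (D1), only $p$ contributes to $\int\delta$. Suppose this
contribution is nonzero, and let $D$ be its part of lowest weight. Comparing lowest order terms in
\eqref{eq:equal} gives $\langle D\rangle^{\GW}=0$ in every curve class and for every $N$. This contradicts
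Lemma~\ref{lem:faithful}. So $\delta^\circ$ vanishes for $x=0$, tangent weights $(-w,v,w-v)$ and
$\ell=nw$. As $n$ varies, these points are Zariski dense in the space with coordinates $(c_2,c_3,\ell)$.
This proves (i).

In Test II we have $x_i=0$ at the fixed points of $X_i$ other than $p$. By (i), again only $p$ contributes
to $\int\delta$. The same argument, with Lemma~\ref{lem:faithful} applied to each $X_i$ in turn, proves (ii).
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix a monomial in the $Q_k$ and the $y_{i,k}$. Let $f$ be a homogeneous component of its coefficient in
$\delta$. It is a polynomial in $c_2,c_3,c_4,\ell,x_1,\dots,x_r$. If $\deg f\ge5$, the corresponding terms
\eqref{eq:local} vanish, because $Y$ has dimension four. We show that $f=0$ if $\deg f\le4$.

Suppose first that the monomial involves some $Q_k$. By (D2), $f$ has degree at most three in each $x_i$.
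Proposition~\ref{prop:vanish}(ii) allows four values for each $x_i$. By interpolation, every coefficient of
$f$ as a polynomial in the $x_i$ vanishes for $c_2=-a^2-b^2$. By (D2) again, these coefficients have degree
at most two, so they involve only $c_2$ and $\ell$. Hence they are zero.

For the remaining monomials we must show that a coefficient $f^\circ(c_2,c_3,x,\ell)$ of $\delta^\circ$ of
degree at most three is zero. The same interpolation, with $r=1$, shows that $f^\circ$ is a constant multiple
of $c_3$. Proposition~\ref{prop:vanish}(i) shows that the constant is zero.

Thus $\int\mathsf G=\int\mathsf N$. The theorem follows from Propositions~\ref{prop:G} and~\ref{prop:N}.
\end{proof}

\appendix
\section{Birational invariance of the descendant correspondence}\label{sec:app}

The descendant correspondence holds for $\PP^3$ by Theorem~\ref{thm:PP}, and for all Fano complete
intersections in projective space by \cite{Ob24}. Theorem~\ref{thm:A} therefore follows from
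Theorem~\ref{thm:B} and the next two results.

\begin{thm}\label{thm:bir}
The descendant correspondence is a birational invariant of smooth projective threefolds.
\end{thm}

\begin{prop}\label{prop:nef}
The descendant correspondence holds if $K_X$ is nef.
\end{prop}

\subsection{Relative vectors}
Embed $\C(q^{1/2})$ diagonally in $\mathbb B=\C((q^{1/2}))\times\C((u))$, and call its elements
\textbf{rational}. The correspondence says that the pairs
$(\langle D\rangle^{\PT},\langle\overline D\rangle^{\GW})$ have rational coefficients.

For a smooth divisor $E\subset V$, let $\cF_n$ be spanned by the partitions of $n$ weighted by $H^*(E)$.
The two relative theories define a vector in $\cF_n\otimes\mathbb B$, where $n=E\cdot\beta$. We use the
compatibility of \eqref{eq:rule} with degeneration \cite{PP17,Ob24}. It says that the pair of invariants of a
smooth fibre is a sum, over splittings of the class and of the insertions, of nondegenerate pairings of relative
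vectors. By \cite{Ob24} this includes insertions of diagonal classes.

Insertions that extend over a degeneration will be coupled to formal supervariables. We work over the ring of
power series in these and the Novikov variables, and write $\mathfrak m$ for the ideal they generate.

\begin{lem}\label{lem:sep}
Let $N$ be a bundle of rank $c\ge1$ on a smooth projective variety $\Gamma$ of dimension $3-c$. Let $E$ be the
divisor at infinity in $\PP(N\oplus\cO)$. The Gromov--Witten vectors of this pair, summed over fibre classes and
with insertions supported on $\Gamma$, separate the elements of $\bigoplus_n\cF_n\otimes\C((u))$.
\end{lem}

\begin{proof}
The rule \eqref{eq:rule} is invertible on insertions supported on $\Gamma$, so we may use ordinary descendants.
Multiply the entry of each partition by $u^2$ for each of its parts. Modulo $u$, only genus zero components with
one contact point remain. The entries, viewed as series in the descendant variables, become the monomials in the
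one-contact series. It suffices to show that the linear parts of the latter are independent.

Let $H$ be the hyperplane class of $E$ and let $0\le j<c$. The invariant with insertion $\tau_m(\gamma)$ along
$\Gamma$ and contact condition $(k,\gamma'H^j)$ vanishes if $\deg\gamma+\deg\gamma'>\dim\Gamma$. In the case of
equality it vanishes unless $m+j=ck-1$, and then it is a nonzero multiple of $\int_\Gamma\gamma\gamma'$
\cite{MP06,HLR08}. So the matrix of linear parts is triangular with nonzero diagonal.
\end{proof}

\begin{lem}\label{lem:bundle}
Let $V$ be the bundle over a smooth projective curve $\Gamma$ associated with two line bundles and a smooth
projective toric surface $S$. Then $V$ satisfies the descendant correspondence.
\end{lem}

\begin{proof}
The ring $H^*(V)$ is generated over $H^*(\Gamma)$ by the toric divisors. By monodromy, both theories are invariant
under the symplectic group of $H^1(\Gamma)$. By the first fundamental theorem of invariant theory, it suffices to
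treat insertions whose odd classes are contracted in pairs. Equivalently, it suffices to treat even insertions,
and pairs of even insertions joined by the diagonal of $\Gamma$. These extend over degenerations of $\Gamma$, and
we couple them to formal variables.

Fix the degree $n$ over $\Gamma$. By Lemma~\ref{lem:sep}, we can choose caps $S\times\PP^1$, with extra insertions
in one fibre, whose Gromov--Witten vectors form a basis of $\cF_n$ modulo $\mathfrak m$. Their Gram matrix consists
of toric invariants, so it is rational. It is invertible on the Gromov--Witten side, and hence on both sides. So
the caps form a basis over $\mathbb B$.

Degenerate $\Gamma$ to two rational curves meeting in $g(\Gamma)+1$ points. Pairing either half with caps gives
toric invariants, which are rational. The invariants of $V$ are obtained by contracting these with the inverse
Gram matrix.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:bir}}
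By weak factorisation \cite{AKMW02}, it suffices to compare $X$ with its blow-up $\widetilde X$ along a point or a
smooth connected curve $\Gamma$. Let $E$ be the exceptional divisor and $P=\PP(N_\Gamma\oplus\cO)$. Let
$\widetilde P$ be the blow-up of $P$ along $\Gamma$. It is a $\PP^1$-bundle over $E$, with sections $E_0$ and
$E_\infty$. The bundle $N_\Gamma$ deforms to a split bundle. So $P$ and $\widetilde P$ satisfy the correspondence,
by Theorem~\ref{thm:PP} or Lemma~\ref{lem:bundle}.

Gluing the caps $(P,E_\infty)$ and $(\widetilde P,E_\infty)$ to $(\widetilde X,E)$ gives degenerations of $X$ and
$\widetilde X$. Gluing them to $(\widetilde P,E_0)$ gives degenerations of $P$ and $\widetilde P$. We couple the
descendants of $H^*(X)$ to formal variables on all pieces. The remaining classes of $\widetilde X$ are supported
on $E$ and are placed in the cap. We use the Novikov variables of $X$.

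Let $\cF=\bigoplus_n\cF_n$. For each basis element $\mu\in\cF_n$ choose an insertion $D_\mu$ supported on
$E_\infty$. Let $O(\mu)$ be the vector of $(\widetilde P,E_0)$ with insertion $D_\mu$, summed over the classes with
$E_\infty\cdot\beta=n$. For each degree over $\Gamma$ this sum is finite. Modulo $\mathfrak m$, the operator $O$
maps $\cF_n$ to $\bigoplus_{n'\le n}\cF_{n'}$, and its diagonal blocks come from the fibre classes of
$\widetilde P\to E$.

By Lemma~\ref{lem:sep} with $c=1$, we can choose the $D_\mu$ so that these blocks are invertible on the
Gromov--Witten side. Their pairings with a basis of fibre class caps are rational, so they are also invertible on
the stable pairs side. Hence $O$ is invertible.

Write the relative vector of $(\widetilde X,E)$ as $O\xi$. Every invariant of $X$ or $\widetilde X$ has the form
$\varphi O\xi$, where $\varphi$ is the pairing with a cap of the corresponding kind. The entries of $\varphi O$ are
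invariants of $P$ or $\widetilde P$, so they are rational. Thus, if $\xi$ is rational, both threefolds satisfy the
correspondence.

Conversely, the caps of either kind separate $\cF$ modulo $\mathfrak m$ on the Gromov--Witten side. For $P$ this
is Lemma~\ref{lem:sep}. For $\widetilde P$, apply that lemma with $c=1$ to the top component of a vector. So the
rational functionals $\varphi O$ of either kind separate $\cF$ modulo $\mathfrak m$. If all $\varphi O\xi$ of one
kind are rational, induction on the order in $\mathfrak m$ shows that $\xi$ is rational. \qed

\subsection{The proof of Proposition~\ref{prop:nef}}
Let $\gamma\in H^{\le2}(X)$. For stable pairs, $\tau_0(\gamma)$ acts as the number $\int_\beta\gamma$. We claim that
\begin{equation}\label{eq:divisor}
 \langle\overline{\tau_0(\gamma)D}\rangle^{\GW}_\beta
 =\Big(\int_\beta\gamma\Big)\langle\overline D\rangle^{\GW}_\beta .
\end{equation}
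Let $D=\prod_j\tau_{k_j}(\gamma_j)$. By \eqref{eq:rule} and the string and divisor equations, the difference of the
two sides is
\[
 \sum_{J\ne\varnothing}\pm\Big\langle\overline{D_{J^c}}\int_X\mathsf R_J\,\gamma\prod_{j\in J}\gamma_j
 \Big\rangle^{\GW}_\beta .
\]
Here $\mathsf R_J$ is a universal polynomial in the Chern classes and the $y_k$, independent of $\gamma$. The
difference vanishes for toric $X$ with $\gamma=1$ and all $\gamma_j=p$. By induction on $|J|$, the invariants of
$\mathsf R_J|_p$ vanish. If $\mathsf R_J$ were nonzero, we could divide it by the largest possible power of $c_1(X)$
and specialise to type I, contradicting Lemma~\ref{lem:faithful}. This proves \eqref{eq:divisor}.

We may therefore remove these insertions. All others have positive degree, except for $\tau_1(1)$. Since $K_X$ is
nef we have $d\le0$. So both sides vanish unless $d=0$ and $D=\tau_1(1)^k$.

If $d=0$, every component of a curve in class $\beta$ has Chern number zero. Pardon's theorem
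\cite[Thm.~1.7]{Par23} gives the correspondence without descendants for cycles whose components all have
nonnegative Chern number. This settles $k=0$.

For $k>0$, the insertion acts as $\partial_u^k$ on the stable pairs side. By degree, $\overline{\tau_1(1)^k}$ is a
universal polynomial in $\tau_1(1)$ and $\tau_0(c_1(X))$. For $d=0$, the dilaton and divisor equations turn it into
a universal differential operator in $u$. By Theorem~\ref{thm:PP}, this operator agrees with $\partial_u^k$ on the
series of the resolved conifold in every degree. These series span an infinite-dimensional space over $\C$, so the
two operators are equal. \qed

\end{document}
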